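\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lab}{Lab}
\DeclareMathOperator{\Quad}{Quad}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
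\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sO}{\mathsf O}
\newcommand{\EO}{\mathsf{EO}}
\newcommand{\bK}{\mathbf K}
\newcommand{\hq}{/\!\!/}
\def\d{\partial}
\def\g{\gamma}

\title{Smooth bundles with aspherical fibres beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all higher rational homotopy groups of $B\Diff_\d(M)$ when $M$ is a sufficiently thickened aspherical manifold of even dimension whose fundamental group satisfies the Farrell--Jones conjecture. They are given by the homology of a complex of graphs mapping to $M$, together with shifted copies of the homology of $M$. Without the Farrell--Jones hypothesis we obtain a formula involving Hermitian $K$-theory. As a special case we compute, for even $d\ge6$, all higher rational homotopy groups of $B\Diff_\d(S^1\times D^{d-1})$, of its topological analogue, and of the unknot component of the space of long knots of codimension two in $D^d$. These had been computed up to degree $d-3$.
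\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and outline}

The classical tools for classifying smooth bundles are surgery, algebraic $K$-theory and higher torsion \cite{FH}, \cite{DWW}. They describe a bundle after it has been multiplied by a large disc, or when the dimension of the base is less than about a third of that of the fibre \cite{Ig}. In this stable setting Goette and Igusa \cite{GI} constructed virtually all exotic smooth structures on bundles with odd dimensional fibres and computed their torsion. For closed even dimensional fibres they conjectured rational rigidity, and Jain \cite{Ja} reformulated and proved this.

Outside the stable range there are many bundles with even dimensional fibres which these invariants do not see. If the fundamental group is infinite, they can span an infinite dimensional space over a single sphere \cite{BG}, \cite{Wa}. The purpose of this paper is to classify them rationally, over spheres of every dimension at least two, for a class of aspherical fibres. Every group with a finite classifying space is the fundamental group of a fibre in this class.

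\subsection{Statement of results}

Throughout the paper $M'$ is a compact connected oriented aspherical smooth manifold, $\pi$ is its fundamental group, $c$ is the cohomological dimension of $\pi$ over $\QQ$, and
\begin{equation}\label{eq:hyp}
M=M'\times[-1,1],\qquad \dim M=d=2n\ge6,\qquad c\le n-2 .
\end{equation}
For example, $M$ can be $X\times D^r$, where $X$ is a closed oriented aspherical manifold of positive dimension, $r\ge\dim X+4$, and $r+\dim X$ is even. Chains and homology have rational coefficients.

Our graphs are finite, may have loops and multiple edges, and have all vertices of valence at least three. For a connected graph $\g$ we write $E$ for the number of edges and $L$ for the first Betti number, or \emph{loop order}. Let $\det\g$ be the line on which $\Aut\g$ acts by the sign of the permutation of the edges. Put
\[
\cG(\pi)=\bigoplus_{\g\text{ connected}}\bigl(C_*(\Map(\g,M))\otimes\det\g\bigr)_{\Aut\g},
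\]
where an $i$-chain is given the degree $i+d(L-1)-E$. The differential is the boundary of chains plus the signed sum over all ways to split a vertex. The splitting terms use the maps $\Map(\g/e,M)\to\Map(\g,M)$. The homology of $\cG(\pi)$ depends only on $\pi$ and $d$. For the trivial group it is Kontsevich's graph homology \cite{Ko}.

\begin{thm}\label{thm:diff}
Suppose that the assembly maps for $K_*(\ZZ\pi)$ and $L_*(\ZZ\pi)$ are rational isomorphisms. Then for every $j\ge2$,
\[
\pi_jB\Diff_\d(M)\otimes\QQ\;\cong\;H_j(\cG(\pi))\oplus\bigoplus_{i\ge n}H_{j+d+1-4i}(\pi).
\]
\end{thm}

The hypothesis follows from the Farrell--Jones conjecture. It holds, for example, for free groups and for fundamental groups of closed nonpositively curved manifolds \cite{BL}, \cite{Weg}.

The theorem is deduced from a statement which needs no such hypothesis. Let $\Bun_\d(TM,TM)$ be the space of bundle maps which are the identity over $\d M$. The \emph{tangential structure space} $\cS(M)$ is the component of the identity in the homotopy quotient $\Bun_\d(TM,TM)\hq\Diff_\d(M)$. Let $\sO$ be the stable isometry group of the hyperbolic $(-1)^n$-quadratic forms over $\ZZ\pi$, and write $KQ_j(\ZZ\pi)=\pi_j(B\sO^+)$.

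\begin{thm}\label{thm:main}
For every $M$ as in \eqref{eq:hyp} and every $j\ge2$,
\[
\pi_j\cS(M)\otimes\QQ\;\cong\;H_j(\cG(\pi))\oplus\bigl(KQ_{j+1}(\ZZ\pi)\otimes\QQ\bigr).
\]
\end{thm}

For the solid torus the answer is purely combinatorial. Replace $C_*(\Map(\g,M))$ by $\QQ[H^1(\g;\ZZ)]$ in the definition of $\cG$, and call the resulting homology $\mathsf B_*$. It splits as $\mathsf B^0_*\oplus\mathsf B'_*$ according to whether the class in $H^1(\g;\ZZ)$ is zero or not. Let $\mathsf P_j=\QQ$ for $j=d-1,d+3,d+7,\dots$, and let $\mathsf P_j=0$ otherwise.

\begin{cor}\label{cor:torus}
Let $d\ge6$ be even and let $j\ge2$.
\begin{enumerate}
\item $\pi_jB\Diff_\d(S^1\times D^{d-1})\otimes\QQ\cong\mathsf B_j\oplus\mathsf B_{j-1}\oplus\mathsf P_j\oplus\mathsf P_{j-1}$.
\item $\pi_jB\Homeo_\d(S^1\times D^{d-1})\otimes\QQ\cong\mathsf B'_j\oplus\mathsf B'_{j-1}$. The group in {\rm(1)} maps onto this one. The kernel, which consists of the exotic smooth structures on the trivial topological bundle, is isomorphic to $\mathsf B^0_j\oplus\mathsf B^0_{j-1}\oplus\mathsf P_j\oplus\mathsf P_{j-1}$.
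\item At the unknot, $\pi_j\Emb_\d(D^{d-2},D^d)\otimes\QQ\cong\mathsf B'_j\oplus\mathsf B_{j-1}\oplus\mathsf P_{j-1}$.
\end{enumerate}
\end{cor}

Graphs of loop order $L$ have degree at least $(d-3)(L-1)$. For $L=2$ the figure eight cancels the dumbbell, and only the theta graph $\Theta$ remains. Hence
\[
H_j(\cG(\pi))\cong\bigl(H_{j-d+3}(\Map(\Theta,M))\otimes\det\Theta\bigr)_{\Aut\Theta}\qquad\text{for }j<2d-6.
\]
In this range the group in (1) is therefore infinite dimensional exactly for $j=d-3$ and $j=d-2$.

The isomorphism in Theorem \ref{thm:main} is induced by a map of spaces. The others are isomorphisms of vector spaces, obtained from it by cancelling finite dimensional summands.

\subsection{Outline of the proofs}

We attach copies of a punctured $S^n\times S^n$ to $M$, indexed by a set $J\subseteq\NN$. This gives moduli spaces $\cM_J$ with $\cM_\emptyset=\cS(M)$. They carry a local system $U_J$ of free $\QQ\pi$-modules, the rational surgery kernel. For infinite $J$ the homology of $\cM_J$ with coefficients in tensor powers of $U_J$ can be computed from the theorem of Galatius and Randal-Williams. We do this in Section 1, where we also show that these coefficients detect all the modules which occur.

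In Section 2 we define a Lie algebra $\fg_J$ of graphs whose edges are labelled by $\pi$ and whose legs are labelled by $U_J$. For $J=\emptyset$ it is $\cG(\pi)$. The key result, Theorem \ref{thm:MC}, is that there are Maurer--Cartan forms on the $\cM_J$ with values in the $\fg_J$ which are strictly compatible with all inclusions of index sets. They are constructed by obstruction theory, using a combinatorial lemma whose proof is postponed to the last subsection.

In Section 3 we show that, for infinite $J$, these forms and the unitary group account for all the higher rational homotopy of $\cM_J$. Multiple disjunction expresses the case $J=\emptyset$ as a homotopy limit of cases with infinite $J$. This gives Theorem \ref{thm:main}.

\subsection{Comparison to earlier work}

Farrell and Hsiang \cite{FH} treated aspherical manifolds in the stable range. For the even dimensional solid torus, Bustamante and Randal-Williams \cite{BRW} computed the rational homotopy groups up to degree $n-3$. Fernandes and Mu\~noz-Ech\'aniz \cite{FM} reached degree $d-3$, for solid tori and for long knots. Corollary \ref{cor:torus} agrees with their results for even $d$ and removes the bound on the degree. Infinite generation in degree $d-3$ is due to Budney--Gabai \cite{BG} and Watanabe \cite{Wa}, who used labelled theta graphs. Further classes in codimension two are detected by graphs in \cite{Ir}. In codimension at least three a complete graph description was given in \cite{FTW}.

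The trivial group is allowed in \eqref{eq:hyp}, and we need that case for Corollary \ref{cor:torus}. There the formula is the one expected for even dimensional discs \cite{KRW3}, \cite{RW}. Our concern is with infinite $\pi$, where the arithmetic groups and semisimple representations used for discs are not available.

Several of our methods come from elsewhere. Stabilizing by handles in order to study a fixed manifold is an idea of Weiss \cite{We}. To our knowledge, the idea of returning from infinite genus by multiple disjunction is due to Krannich and Kupers. Propositions \ref{prop:tensorial} and \ref{prop:stable} adapt arguments of Kupers and Randal-Williams \cite{KRW2}, \cite{KRW1}. Lemma \ref{lem:detect} is a cross-effect argument in the spirit of \cite{DV}. For trivial $\pi$, Lie algebras like $\fg_J$ and their stable homology appear in \cite{CW}, \cite{FNW}. Our obstruction theory, including its use of a reflection, is analogous to the intrinsic formality theorem of Fresse and Willwacher \cite{FW}.

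We prove nothing about odd dimensions or about closed aspherical fibres. For the latter, the estimate \eqref{eq:bound} fails.

\section{Stabilization by handles}

\subsection{Moduli spaces}

Put $R=\QQ\pi$. Tensor products are over $\QQ$ unless marked otherwise. Since $c<\dim M'$, the boundary of $M'$ is not empty, and we take the base point in $\d M'\times0$. Let $\rho$ be the reflection of $[-1,1]$, and let $M^+$ be $M$ with an open collar attached.

Let $W$ be the plumbing of two copies of $S^n\times D^n$. It has an immersion into $\RR^d$ which is a standard embedding on each copy and commutes with a reflection. To obtain it, thicken two round $n$-spheres which are symmetric about a hyperplane and meet transversely in two points of that hyperplane. Attach copies $W_i$ of $W$, $i\in\NN$, to $M$ along disjoint $\rho$-invariant discs in $\d M$ near the base point. We call them \emph{blocks}. For finite $S\subset\NN$ put
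\[
N_S=M\cup\bigcup_{i\in S}W_i .
\]
The identity of $M$ extends to compatible $\rho$-equivariant immersions $N_S\to M^+$, whose derivative we call $\ell$. Let $\d_+=M'\times1$, and let $\d_-$ be the closure of the rest of $\d N_S$. Then $N_S$ is obtained from a collar of either $\d_+$ or $\d_-$ by attaching $n$-handles.

Let $\cM_S$ be the component of $\ell$ in $\Bun_\d(TN_S,TM^+)\hq\Diff_\d(N_S)$, where the bundle maps agree with $\ell$ near the boundary. Extending over blocks by $\ell$ and by the identity makes this a functor of $S$. For any $J\subseteq\NN$ let $\cM_J$ be the homotopy colimit of the smooth singular complexes of the $\cM_S$ with $S\subseteq J$. For finite $J$ this does not change the homotopy type. The $\cM_J$ are subcomplexes of $\cM=\cM_\NN$. Each simplex $\sigma$ has a finite \emph{support} $S(\sigma)$, and $\sigma$ lies in $\cM_J$ if and only if $S(\sigma)\subseteq J$. The involution $\rho$ acts on $\cM$ and preserves supports.

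Other objects indexed by an infinite set are likewise colimits over its finite subsets. In the rest of this section $S$ is finite and $J$ is infinite.

\subsection{Unitary groups}

The right $\ZZ\pi$-module $\pi_nN_S$ is free on classes $e_i,f_i$, $i\in S$. It carries Wall's intersection form $\lambda$ and quadratic refinement, for which this basis is hyperbolic \cite[Ch.~5]{Wall}. Let $\sO_S$ be its isometry group and put $U_S=\pi_nN_S\otimes\QQ$. Let $\Gamma_S=\pi_1\cM_S$, and let $G_S$ and $\cI_S$ be the image and the kernel of $\Gamma_S\to\sO_S$.

For $p,q\in U_J$ define
\[
X_{p,q}(u)=p\,\lambda(q,u)-(-1)^nq\,\lambda(p,u).
\]
If $p,q$ are $\ZZ\pi$-multiples of basis vectors from different blocks, then $X_{p,q}^2=0$ and $1+X_{p,q}\in\sO_J$. These elements generate the elementary subgroup $\EO_J$. By the unitary Whitehead lemma \cite[\S5.4]{HO}, it is perfect and is the commutator subgroup of $\sO_J$. It is also generated by the elements $\alpha\oplus\alpha^{-1}$, where $\alpha\in\sO_S$ and $\alpha^{-1}$ acts on a disjoint copy of $S$.

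In particular, modulo $\EO_J$ an isometry can be moved off any finite set of blocks. So a group between $\EO_J$ and $\sO_J$ acts trivially on $H_*(\EO_J;A)$ whenever its module $A$ is a subquotient of a sum of tensor powers of $U_J$.

\begin{lem}\label{lem:image}
$G_J$ contains $\EO_J$.
\end{lem}

\begin{proof}
Let $\alpha\in\sO_S$. By \cite[Thm.~5.2]{Wall} and the Whitney trick, the pairs $\alpha e_i,\alpha f_i$ are represented by disjoint embeddings of $W$ in $N_S$ on which $\ell$ is standard up to homotopy. Exchange each of these with a new block, by a diffeomorphism supported in a copy of $W\natural W$. Then exchange the new blocks with the original ones. The composite induces $\alpha\oplus\alpha^{-1}$ or its inverse.

Such a diffeomorphism preserves $\ell$ up to homotopy away from a point. So it changes the homotopy class of $\ell$ by the action of an element of the abelian group $\pi_dSO(d)$. That action can be performed in a collar, and hence commutes with diffeomorphisms. Commutators of products of our diffeomorphisms therefore preserve the class of $\ell$. Thus $G_J\supseteq[\EO_J,\EO_J]=\EO_J$.
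\end{proof}

\begin{prop}\label{prop:unitary}
Let $T$ be a finite set. Contraction with $\lambda$ along all pairings of $T$ gives a map to a trivial module,
\[
U_J^{\otimes T}\longrightarrow\bigoplus_{\text{pairings of }T}R^{\otimes|T|/2},
\]
which induces an isomorphism on $H_*(G_J;-)$.
\end{prop}

\begin{proof}
Let $F$ be a polynomial functor from finitely generated free $\ZZ\pi$-modules to rational vector spaces. Djament's theorem \cite{Dj} gives a natural isomorphism
\[
H_*(\sO_J;F)\cong H_*(\sO_J)\otimes\Tor_*(\QQ[\Quad],F).
\]
Here $\Quad(P)$ is the group of $(-1)^n$-quadratic forms on $P$, and $\Tor$ is taken over the category of these modules.

Take $F(P)=(P\otimes\QQ)^{\otimes T}$. The reduced chains of $K(P,r)$ are projective functors of $P$. After a shift by $r$ they resolve $P\otimes\QQ$ in a range which grows with $r$. Using their tensor power, we see that $\Tor_i$ is, for large $r$, the $T$-th cross-effect of $H_{i+r|T|}(\Quad(P_\bullet))$. Here $P_\bullet$ is dual to a sum of copies of $K(\ZZ\pi,r)$ indexed by $T$.

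The simplicial abelian group $\Quad(P_\bullet)$ has rational homotopy only in degree $2r$. There it consists of a copy of $R$ for each two-element subset of $T$, and of terms involving a single element of $T$. Its homology is the symmetric algebra on this space. Below degree $r(|T|+1)$, the only monomials which involve every element of $T$ are those given by pairings. So $\Tor_i=0$ for $i>0$, and $\Tor_0$ is the stated sum.

This proves the proposition with $\sO_J$ in place of $G_J$. Thus the map is onto, and its kernel $A$ has $H_*(\sO_J;A)=0$. Since $\sO_J$ acts trivially on $H_*(\EO_J;A)$, the lowest nonzero such group would survive in the Hochschild--Serre spectral sequence. Hence $H_*(\EO_J;A)=0$, and then $H_*(G_J;A)=0$.
\end{proof}

\subsection{Tensorial modules}

\begin{defn}
A $\QQ\Gamma_J$-module is {\bf tensorial} if it has a finite filtration in which each quotient is a subquotient of a direct sum of copies of one tensor power $U_J^{\otimes i}$, $i\ge0$.
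\end{defn}

This class is closed under subquotients, extensions and tensor products, and $\cI_J$ acts nilpotently on its members. Suppose that $\Gamma_J$ acts up to homotopy on a simply connected space. By the bar and cobar spectral sequences, the homology groups of the space are all tensorial if and only if its rational homotopy groups are.

\begin{lem}[Detection]\label{lem:detect}
If $A$ is a nonzero tensorial $G_J$-module, then $(A\otimes U_J^{\otimes r})_{G_J}\ne0$ for some $r\ge0$.
\end{lem}

\begin{proof}
Coinvariants are right exact, so we may assume that $A$ is a subquotient of a sum of copies of $U_J^{\otimes i}$. The coinvariants for $G_J$ and for $\EO_J$ agree. Taking logarithms of elementary transformations shows that $X_{p,q}$ acts on $A$, as a derivation of tensors, whenever $p$ and $q$ involve disjoint sets of blocks.

Let $x\in A$ and $p_1,\dots,p_r\in U_J$. Choose a finite set $S$ containing the blocks involved in the $p_t$ and in a representative of $x$. For distinct $a_1,\dots,a_r\in J\setminus S$ put
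\[
y(a_1,\dots,a_r)=X_{e_{a_1},p_1}\cdots X_{e_{a_r},p_r}\,x .
\]
Whether this vanishes does not depend on the $a_t$, since even permutations of blocks lie in $\EO_J$. It vanishes for $r>i$, because each operator uses up a tensor factor in $U_S$. Take $r$ maximal such that some $y$ is nonzero.

Identify two functions of $(a_1,\dots,a_r)$ if they agree on all tuples avoiding some finite set. Then $x\otimes p_1\otimes\dots\otimes p_r\mapsto y$ is a nonzero linear map on $A\otimes U_J^{\otimes r}$. We show that it is invariant under each generator $g=1+X_{p,q}$ of $\EO_J$.

Enlarge $S$ so that $p,q\in U_S$. Applying $g$ to $x$ and to the $p_t$ replaces $y$ by $gy$. Let $b$ be a further unused index. By maximality, $X_{e_b,p}\,y=X_{e_b,q}\,y=0$. Conjugating by an element of $\EO_J$ which takes $e_b$ to $f_b$ and involves only unused blocks, we also get $X_{f_b,q}\,y=0$. Since $[X_{e_b,p},X_{f_b,q}]=\pm X_{p,q}$, it follows that $X_{p,q}\,y=0$. Hence $gy=y$.
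\end{proof}

\begin{prop}\label{prop:tensorial}
The modules $\pi_j\cM_J\otimes\QQ$, $j\ge2$, are tensorial. The group $\cI_J$ has a finite filtration by normal subgroups of $\Gamma_J$ whose quotients are abelian and become tensorial after tensoring with $\QQ$.
\end{prop}

\begin{proof}
We work with $N=N_S$. All the filtrations below are natural in $S$ and have length independent of $S$, so they pass to the colimit. ``Tensorial'' refers to the rationalized colimit. We use repeatedly that $\pi_j$ of a space of sections over a finite pair $(P,P')$, with fibre $F$ and $j\ge1$, has a natural finite filtration by subquotients of the groups $H^p(P,P';\pi_{p+j}F)$.

The universal cover $\widetilde N$ has homology $\QQ\oplus U_S$. So the higher homotopy groups of $N$ are tensorial. So is $H^*(N,\d N)$, and therefore so are the terms which filter the homotopy groups of $\Bun_\d(TN,TM^+)$. It remains to consider $\Diff_\d(N)$ with the conjugation action. Diffeomorphisms supported in a collar of $\d_+$ give classes which are fixed by this action.

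\emph{Components.} Consider the mapping classes which act trivially on $\pi_nN$. They are homotopic to the identity relative to $\d_-$. Their homotopy classes relative to $\d N$ thus form a subquotient of $\pi_1\Map_\d(\d_+,N)$. This group is filtered by subquotients of the tensorial groups $H^p(M',\d M';\pi_{p+1}N)$.

By the surgery exact sequence, the homotopically trivial mapping classes modulo pseudoisotopy are filtered by subquotients of $[\Sigma(N/\d N),G/O]$ and of $L_{d+2}(\ZZ\pi)$. The first group is tensorial and the second is realized in the collar. Finally, Hudson's theorem \cite{Hu}, applied to the $n$-handles, shows that a diffeomorphism pseudoisotopic to the identity is isotopic to one supported in the collar.

\emph{Higher homotopy groups.} By isotopy extension, $\pi_j\Diff_\d(N)$ modulo the classes from the collar injects into $\pi_j\Emb_{\d_-}(N,N)$. Since $n\le d-3$, this group is computed by a finite stage of the Taylor tower of embedding calculus, and the stage depends only on $j$ and $n$ \cite{GW}, \cite{GK}. The first stage is $\Bun_{\d_-}(TN,TN)$. For $r\ge2$ the $r$-th layer is a space of $\Sigma_r$-equivariant sections over $N^r$, relative to the set $\Delta$ where two points coincide or one point lies in $\d_-$. Its fibre $F_r$ is the total homotopy fibre of the cube of configuration spaces of subsets of $r$ points in $N$.

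The tower is natural for diffeomorphisms and for extension by the identity \cite{KRW2}, \cite{KK}. On the layers, extension by the identity extends a section by the base section, because a configuration which meets a new block has fewer than $r$ points in $N$.

For a $\QQ[\pi^r]$-module $A$, the diagonals filter $H^*(N^r,\Delta;A)$ by subquotients of finite sums of the groups
\[
H^*\bigl((N,\d_-)^i;A\bigr)=U_S^{\otimes i}\otimes_{\pi^i}A,\qquad 1\le i\le r .
\]
The case $i=1$ also deals with the first stage. So it suffices to show that the homotopy groups of $F_r$ are tensorial. They are built from the higher homotopy groups of configuration spaces of $N$. The universal cover of such a space is the complement in $\widetilde N^i$ of the diagonals $x_a=gx_b$, $g\in\pi$. The Gysin sequences of these diagonals filter its homology by subquotients of sums of tensor powers of $H_*(\widetilde N)$ of order at most $i$. Hence its homology is tensorial, and so is its homotopy.
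\end{proof}

\subsection{Stable homology}

For a nonempty finite set $T$ put $R_T=(R^{\otimes T})_\pi$. This is the $\pi^T$-module induced from the trivial module of the diagonal subgroup. Since $\lambda$ is unimodular,
\[
(U_S^{\otimes T})_\pi=\Hom_{\pi^T}(U_S^{\otimes T},R_T).
\]

Let $A$ be a free $R$-module, regarded as a local system on $N_S$. Then $H^*(N_S,\d_\pm;A)$ is $U_S\otimes_\pi A$ in degree $n$ and is zero otherwise. The same holds for $H^*(N_S,\d N_S;A)$ in degrees below $d$. So the total space of the universal bundle over $\cM_S$ has a unique class $\eta$ of degree $n$, relative to the fibrewise boundary and with coefficients in $U_S$, which restricts on each fibre to the identity in $\Hom_\pi(U_S,U_S)$. Integration along the fibre defines
\[
\kappa_T=\int\eta^T\in H^{n(|T|-2)}\bigl(\cM_S;(U_S^{\otimes T})_\pi\bigr),\qquad |T|\ge2 .
\]
For $|T|=2$ this is $\pm\lambda$. For signs we use the Koszul rule with $U_S$ in homological degree $n$, so that $\eta$ and $\kappa_T$ are even.

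\begin{prop}\label{prop:stable}
Cap product with the classes $\prod_B\kappa_B$ gives an isomorphism
\[
H_*(\cM_J;U_J^{\otimes T})\cong\bigoplus_{\{B\}}\ \bigotimes_BR_B .
\]
The sum is over the partitions of $T$ into parts $B$ with at least two elements, and $R_B$ has degree $n(|B|-2)$. In particular $\cM_J$ is rationally acyclic.
\end{prop}

\begin{proof}
We use the theorem of Galatius and Randal-Williams \cite[Thm.~1.5]{GRW}. Replace $TM^+$ by an oriented $d$-plane bundle $\theta$ which extends it over a space $P\supseteq M^+$, such that the maps $N_S\to P$ are $n$-connected. The theorem says that the resulting version of $\cM_J$ has the homology of a component of $\Omega^\infty P^{-\theta}$. Its rational homology is therefore the symmetric coalgebra on $H_{>d}(P)$, shifted down by $d$. The isomorphism is given by products of fibre integrals.

Let $P\to M^+$ be the fibrewise product, over $t\in T$, of the bundles of Eilenberg--Mac\,Lane spaces $K(R,q)$, where $q>d$ is even. The group $(\QQ^\times)^T$ acts on $P$, and we look at the homology of weight one in every variable. For $\emptyset\neq B\subseteq T$, the part of $H_*(P)$ which has weight one in $B$ and weight zero elsewhere is $H_*(M;R^{\otimes B})=R_B$, in degree $q|B|$. The part of weight zero has degree less than $d$. So the theorem gives the sum of $\bigotimes R_B$ over all partitions of $T$.

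On the other hand, the new moduli space fibres over $\cM_J$, and the fibre is a space of sections. By Poincar\'e duality it is the product of $K(\QQ,q-d)^T$ and a bundle with fibre $K(U_J,q-n)^T$. The first factor is split off by the fibre integrals for $|B|=1$. Removing it removes the partitions which have a part with one element. The homology of the second factor in our weight is $H_*(\cM_J;U_J^{\otimes T})$, shifted by $(q-n)|T|$. On that factor the $t$-th fundamental class of $P$ pulls back to the contraction of $\eta$ with the fundamental class of the $t$-th copy of $K(U_J,q-n)$. So the remaining fibre integrals are the $\kappa_B$.
\end{proof}

\begin{lem}\label{lem:contract}
Let $T=T_1\sqcup T_2$ with $|T_1|,|T_2|\ge2$. Contracting the factors $x$ and $y$ of $\kappa_{T_1\sqcup x}\cdot\kappa_{T_2\sqcup y}$ with $\lambda$ gives $\kappa_T$ in the cohomology of $\cM_S$, up to a sign depending only on $n$.
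\end{lem}

\begin{proof}
Regard $\eta^{T_1}$ as a class relative to $\d_-$ and $\eta^{T_2}$ as a class relative to $\d_+$. The two Serre spectral sequences have a single row. So $\xi\mapsto\int\xi\eta$ identifies the relative cohomology of the total space with $H^{*-n}(\cM_S;U_S^{\otimes T_i}\otimes_\pi U_S)$. By multiplicativity, the pairing $\int\xi_1\xi_2$ corresponds to the intersection pairing $\lambda$ on the coefficients.
\end{proof}

We choose the sign of $\lambda$ so that the sign in the lemma is $+$.

\section{The graph model}

\subsection{Labelled graphs}

From now on graphs may have legs, which count towards the valence. A connected graph without edges is a \emph{corolla}. We also write $V$ and $E$ for the sets of vertices and edges, and $T$ for the set of legs. For a connected graph the valence condition gives
\begin{equation}\label{eq:edges}
E\le3(L-1)+|T| .
\end{equation}
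Put
\[
\fg_J(\g)=C_*(\widetilde M^V)\otimes_{\pi^V}\bigl(R^{\otimes E}\otimes U_J^{\otimes T}\bigr),\qquad
\fg_J=\bigoplus_{\g\text{ connected}}\fg_J(\g)_{\Aut\g}.
\]
The copy of $\pi$ at a vertex acts on the adjacent legs and ends of edges. Reversing an edge applies the involution of $R$ to its label. We give vertices, edges and legs the degrees $-d$, $d-1$ and $n$, and use the Koszul rule. Thus a $0$-chain has degree
\begin{equation}\label{eq:degree}
d(L-1)-E+n|T|\ \ge\ (d-3)(L-1)+(n-1)|T| .
\end{equation}
This is at least $2$, and only finitely many graphs occur in each degree.

There are two operations of degree $-1$. \emph{Splitting} a vertex creates an edge labelled $1$ and applies the diagonal of $\widetilde M$. \emph{Joining} two legs labelled $u,v$ creates an edge labelled $\lambda(u,v)$; if the legs lie in different graphs, we take the shuffle product of the chains. On $\Sym\fg_J$, consider the boundary of chains plus the sum of all splittings minus the sum of all joinings. Its square is zero, because edges are odd and two new edges can be created in either order. This makes $\Sym\fg_J$ the Chevalley--Eilenberg complex of a dg Lie algebra structure on the desuspension of $\fg_J$. The bracket joins two different graphs.

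Let $Y_J$ be the simplicial set of Maurer--Cartan elements with coefficients in polynomial forms on simplices. We use the following standard facts \cite{Be}. The space $Y_J$ is simply connected, and $\Omega Y_J$ is naturally equivalent to the Eilenberg--Mac\,Lane space of the desuspended chain complex $\fg_J$. So $\pi_jY_J=H_j(\fg_J)$. Integrating the exponential of a Maurer--Cartan element gives a quasi-isomorphism $C_*(Y_J)\to\Sym\fg_J$. These facts pass from finite type to our case by filtered colimits. All of this is equivariant for $G_J$ and natural in $J$.

Since $M$ is aspherical, the natural map $\Map(\g,M)\to(\widetilde M^V\times\pi^E)/\pi^V$ is a weak equivalence. Hence $H_*(\fg_\emptyset)=H_*(\cG(\pi))$.

\begin{prop}\label{prop:model}
For infinite $J$, the homology of $(\Sym\fg_J\otimes U_J^{\otimes T})_{G_J}$ is the sum over partitions in Proposition \ref{prop:stable}. The isomorphism projects to unions of corollas, pairs each of their legs with an element of $T$, and pairs the remaining elements of $T$ with each other.
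\end{prop}

\begin{proof}
By Proposition \ref{prop:unitary} the complex is spanned by possibly disconnected graphs with a pairing, labelled by $R$, of the union of their legs and $T$. Draw a pair of two legs as a dashed edge. Joining then turns a dashed edge into an ordinary edge with the same label.

Filter by the total number of edges of both kinds. This removes splitting from the differential. For a fixed underlying graph, each edge now contributes an acyclic tensor factor $(\text{dashed}\to\text{ordinary})$. So only the graphs without edges remain. A corolla whose legs are paired with $B\subseteq T$ contributes $H_*(M;R^{\otimes B})=R_B$, and a pair $B\subseteq T$ contributes $R=R_B$.
\end{proof}

\subsection{Forms with supports}

Let $\cP(\g)$ be the complex of polynomial forms on $\cM$ which take values in $\fg_{S(\sigma)}(\g)$ on each simplex $\sigma$. Restrictions to faces are compared by means of the inclusions $\fg_{S'}\subseteq\fg_S$. We write $D$ for its differential, which combines the exterior derivative and the boundary of chains.

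Suppose that $\g$ is connected and has legs. Then $\pi^V$ acts freely on $\pi^{E\sqcup T}$. The quotient $\Lab(\g)$ is a $\pi^T$-set, and $\fg_S(\g)$ is quasi-isomorphic to $\Hom_{\pi^T}(U_S^{\otimes T},\QQ[\Lab\g])$. Let $C(T)$ be the complex of chains on $\cM$ with coefficients $U_{S(\sigma)}^{\otimes T}$ on $\sigma$, where face maps use orthogonal projections. It is a complex of free $\pi^T$-modules. The de Rham theorem, proved by induction over skeleta, gives
\begin{equation}\label{eq:ext}
H^q\cP(\g)=\Ext^q_{\pi^T}\bigl(C(T),\QQ[\Lab\g]\bigr),
\end{equation}
where $q$ is the degree of forms.

For $|T|\ge3$ the classes $\kappa_T$ come from a class in $H^*\cP(\text{corolla})$. To see this, represent $\eta$ by closed real forms, one simplex at a time. Over $\sigma$, with $S=S(\sigma)$, we want a form on $\sigma\times N_S$ which vanishes near $\d N_S$. Over a face $\sigma'$ it must be the form already chosen on $\sigma'\times N_{S(\sigma')}$, extended by fixed forms inside the other blocks. The obstruction lies in $H^{n+1-\dim\sigma}(N_S,\d N_S;U_S)$. This group is zero if $\dim\sigma\ge2$. If $\dim\sigma=1$, the obstruction vanishes because the classes at the two ends agree. The fixed forms contribute nothing to $\int\eta^T$, since $n|T|>d$. So $\int\eta^T$ satisfies the support condition. A $\QQ$-linear retraction $\RR\to\QQ$ makes the class rational without changing its restrictions to the $\cM_S$.

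The coefficient system $U_{S(\sigma)}$ is resolved by $\bigoplus_{i\notin S(\sigma)}U_{\{i\}}\to U_\NN$. Taking the tensor power, we find that $C(T)$ is quasi-isomorphic to the total complex
\begin{equation}\label{eq:res}
\bigoplus_{T'\subseteq T}\ \bigoplus_{f:T'\to\NN}\ \bigotimes_{t\in T'}U_{\{f(t)\}}\otimes C_*\bigl(\cM_{\NN\setminus f(T')};U_\NN^{\otimes(T\setminus T')}\bigr),
\end{equation}
in which the summand for $T'$ is shifted up by $|T'|$. Only moduli spaces of infinite genus occur here. Let $C_0(T)$ be the quotient complex obtained by replacing each $C_*$ by its $H_0$.

\begin{prop}\label{prop:split}
Cap products with the classes $\kappa_B$ give an equivalence of complexes of $\pi^T$-modules
\[
C(T)\simeq\bigoplus R_{B_1}\otimes\dots\otimes R_{B_k}\otimes C_0(T_0).
\]
The sum is over the decompositions $T=B_1\sqcup\dots\sqcup B_k\sqcup T_0$ in which the $B_i$ are unordered and have at least three elements.
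\end{prop}

\begin{proof}
Define the cap product with $\kappa_B$ on \eqref{eq:res} to be zero on the summands for which $T'$ meets $B$. This is a chain map, because $\kappa_B$ vanishes on $U_{\{i\}}$ over $\cM_{\NN\setminus i}$. Now filter by $|T'|$. Over $\cM_J$, where $J=\NN\setminus f(T')$, the system $U_\NN$ is the sum of $U_J$ and a trivial system. So the map is an equivalence on each graded piece by Proposition \ref{prop:stable}. The parts with two elements and the trivial factors make up $H_0$.
\end{proof}

We say that a summand has \emph{type} $(k,m)$ if there are $k$ parts $B_i$ and $|T_0|=m$. By Shapiro's lemma its contribution to \eqref{eq:ext} is
\begin{equation}\label{eq:shapiro}
\Ext^{\,q-n|T|+dk+nm}_{\pi^k\times\pi^m}\bigl(C_0(T_0),\QQ[\Lab\g]\bigr).
\end{equation}
Put $\beta(1)=n-1$, and $\beta(m)=(n+1)m/2$ for $m\ne1$. Then \eqref{eq:shapiro} vanishes unless
\begin{equation}\label{eq:bound}
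q-n|T|\le-(n+2)k-\beta(m).
\end{equation}
Indeed, $R_B$ has projective dimension $c$ and lies in degree $n(|B|-2)$. So it contributes at most $c-2n\le-(n+2)$ to $q-n|T|$. This applies to the $B_i$ and to the pairs which occur in the terms of $C_0(T_0)$. Every other element of $T_0$ gives a free module in degree at most one. It contributes at most $1-n\le-(n+1)/2$.

\subsection{The Maurer--Cartan form}

We need a vanishing result for the following complex. Fix $L,k,m\ge0$ and a $\QQ$-linear functor $F$ from $\QQ[\pi^k\times\pi^m]$-modules to vector spaces. Consider connected graphs of loop order $L$ with $m$ numbered legs. All their other legs carry one of $k$ colours, and each colour occurs at least three times. The group $\pi^k\times\pi^m$ acts on $\Lab(\g)$, diagonally on the legs of each colour.

If $e$ is not a loop, then $\Lab(\g/e)=\Lab(\g)$. A \emph{leaf} is a vertex which meets exactly one end of an edge and otherwise only legs of one colour. Replacing a leaf $v$ and its edge by one leg of that colour gives a graph $\g-v$. We identify $\Lab(\g-v)$ with the subset of $\Lab(\g)$ on which the legs at $v$ have equal labels. Put
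\[
\mathcal D^E=\prod_{\g\text{ with $E$ edges}}\bigl(F(\QQ[\Lab\g])\otimes\det\g\bigr)^{\Aut\g},
\]
\[
(\delta x)(\g)=\sum_e\pm x(\g/e)-\sum_v\pm x(\g-v).
\]
In both sums the sign is that of deleting the edge in question from $\det\g$. Terms in which a colour occurs fewer than three times are zero.

\begin{lem}[Pruning Lemma]\label{lem:prune}
We have $H^E(\mathcal D)=0$ for $E>\max\{k,\,3(L+k-1)+m\}$, except possibly when $(k,m)=(1,0)$ and $L\le1$.
\end{lem}

This is proved in Subsection \ref{ss:prune}. We now come to the key result.

\begin{thm}\label{thm:MC}
There is a Maurer--Cartan form $\phi$ on $\cM$ which takes values in $\fg_{S(\sigma)}$ on each simplex $\sigma$, and whose corolla components represent the classes $\kappa_T$.
\end{thm}

\begin{proof}
Write $\phi=\sum\phi(\g)/|\Aut\g|$ with $\phi(\g)\in\cP(\g)^{\Aut\g}$. The equation to be solved is
\begin{equation}\label{eq:MC}
D\phi(\g)=\sum_e\pm\bigl(\mathrm{split}_e\,\phi(\g/e)-\mathrm{join}_e\,\phi(\g\setminus e)\bigr).
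\end{equation}
Here $\g\setminus e$ is obtained by cutting $e$ into two legs. If it is disconnected, we take the product of the two forms. The first term is omitted when $e$ is a loop.

\emph{Step 1: the reflection.} The involution $\rho$ acts on the local systems $U_S$ and changes the sign of $\lambda$. Let it act on $\fg_S(\g)$ by its action on the labels of the legs, multiplied by $(-1)^{1-L}$. This action commutes with splitting and joining. The class $\eta$ is invariant and the orientation of the fibre is reversed. So the class $\kappa_T$ on $\cM_S$ is invariant under this action. By averaging we choose closed, symmetric, $\rho$-invariant forms for the corollas. We carry out the whole construction with $\rho$-invariant forms.

A class of type $(1,0)$ in $H^*\cP(\g)$ is $\kappa_T$ followed by an element of $\Ext_{\pi^T}(R_T,\QQ[\Lab\g])$. Comparing the sign for $\g$ with the sign for the corolla, we see that $\rho$ acts on it by $(-1)^L$. So type $(1,0)$ does not occur when $L=1$.

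\emph{Step 2: the obstruction.} We use induction on $L$, and for fixed $L$ induction on $E$. Suppose that \eqref{eq:MC} has been solved for all earlier graphs. Then its right side is closed, and defines a class $o(\g)\in H^*\cP(\g)$. If $\g$ has no legs, this class vanishes: $\cM$ is rationally acyclic and the forms have positive degree. Otherwise $q-n|T|=d(L-1)-E+1$ by \eqref{eq:degree}. By \eqref{eq:bound}, type $(k,m)$ can occur in this degree only if
\begin{equation}\label{eq:need}
E\ge2n(L-1)+(n+2)k+\beta(m)+1 .
\end{equation}

\emph{Step 3: one edge.} For $L=E=1$, no type satisfies \eqref{eq:need}. For $L=0$ and $E=1$ we have $|T|\ge4$, and only the type $(1,0)$ satisfies it. The group \eqref{eq:shapiro} is then $\Hom_{\pi^T}(R_T,\QQ[\Lab\g])$. By Proposition \ref{prop:stable} its elements are detected on the spaces $\cM_S$. There $o(\g)$ vanishes by Lemma \ref{lem:contract}. So these equations can be solved, and the contraction formula holds with supports.

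\emph{Step 4: more edges.} Let $E\ge2$. Consider the complex $\prod_\g(H^*\cP(\g))^{\Aut\g}$, where $\g$ has loop order $L$ and at least one leg. Its differential $\delta$ is splitting minus joining with a corolla form $\kappa$. It raises $E$ by one and preserves $q-n|T|$.

The obstruction is a cocycle. This is the Bianchi identity for the curvature of the partial solution, evaluated on graphs with $E+1$ edges. In that identity the curvature of every earlier graph is zero. What remains are the splitting terms and the terms in which cutting an edge separates off a corolla.

Suppose that $o=\delta x$. Subtract closed forms representing $x$ from the $\phi(\g)$ with loop order $L$ and $E-1$ edges. This preserves the equations already solved and the corolla forms, and it removes the obstruction. Each form is changed at most once in the course of the induction. So it suffices to show that the $\rho$-invariant cohomology of our complex vanishes at $E$, for the value of $q-n|T|$ found in Step 2.

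Filter the complex by the lexicographic order on types. By \eqref{eq:bound} only finitely many types occur. Splitting preserves the type. Joining a corolla to a leg in $T_0$ gives a class which still factors through the cap products with the $\kappa_{B_i}$. So it increases $k$, or it preserves $k$ and increases $m$.

Joining a corolla to a leg in $B_i$ replaces that leg by the other legs of the corolla. On coefficients this is induction along the diagonal homomorphism from the copy of $\pi$ at the old leg to the copies at the new legs. By Step 3 it turns $\kappa_{B_i}$ into the class $\kappa$ of the enlarged part. Under Shapiro's lemma it is therefore the map induced by $\Lab(\g-v)\subseteq\Lab(\g)$. Hence the graded piece of type $(k,m)$ consists of the $\Sigma_k\times\Sigma_m$-invariants in the complex $\mathcal D$ for the functor \eqref{eq:shapiro}.

The type $(1,0)$ with $L=1$ was excluded in Step 1. For type $(1,0)$ with $L=0$, the group \eqref{eq:shapiro} is $\Ext^{1-E}=0$. In the other cases we check that \eqref{eq:need} puts $E$ in the range of Lemma \ref{lem:prune}.

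First, $E>k$. This is clear for $k\le1$, and for $k\ge2$ it follows from $E\ge(n+2)k-2n+1$. Next,
\[
E-3(L+k-1)-m\ \ge\ (2n-3)(L-1)+(n-1)\bigl(k+\tfrac m2\bigr)+1 .
\]
The right side is positive if $L\ge1$ or $k+m/2\ge2$. In the remaining cases $3(L+k-1)+m\le1<E$. So the Pruning Lemma applies and the induction continues.
\end{proof}

\section{Main theorems}

\subsection{Infinite genus}

Let $\bK$ be the product of the spaces $K(KQ_j(\ZZ\pi)\otimes\QQ,j)$, $j\ge2$. Since $B\sO_\NN^+$ is an H-space, it has a map to $\bK$ which is an isomorphism on higher rational homotopy groups. For $J\subseteq\NN$ let $Z_J$ be the homotopy fibre of $BG_J\to\bK$.

The map $\cM\to\bK$ is null homotopic, because $\cM$ is rationally acyclic. One null homotopy gives compatible lifts $\cM_J\to Z_J$ for all $J$. The form $\phi$ gives compatible maps $\cM_J\to Y_J\hq G_J$. Together they give
\begin{equation}\label{eq:compare}
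\cM_J\longrightarrow(Y_J\hq G_J)\times_{BG_J}Z_J .
\end{equation}
Let $X_J$ be the covering of $\cM_J$ with fundamental group $\cI_J$. Taking homotopy fibres over $BG_J$, we obtain maps
\[
\Phi_J:X_J\longrightarrow Y_J\times\Omega\bK
\]
which are natural in $J$.

\begin{thm}\label{thm:infinite}
For infinite $J$, the map $\Phi_J$ is an isomorphism on $\pi_j\otimes\QQ$ for all $j\ge2$.
\end{thm}

\begin{proof}
The map $B\EO_J\to\bK$ is a rational homology equivalence. The abelian group $G_J/\EO_J$ is torsion, since it is a quotient of $H_1(\cM_J;\ZZ)$. It acts trivially on $H_*(\EO_J)$. So $BG_J\to\bK$ is also a rational homology equivalence, and $Z_J$ is rationally acyclic. Proposition \ref{prop:unitary} and the Serre spectral sequence over the simply connected space $\bK$ now show that $H_*(Z_J;U_J^{\otimes T})$ is $(U_J^{\otimes T})_{G_J}$, concentrated in degree zero.

As a $G_J$-module, each term of $\Sym\fg_J$ is a summand of a sum of tensor powers of $U_J$. So the homology of the target of \eqref{eq:compare} with coefficients in $U_J^{\otimes T}$ is the homology computed in Proposition \ref{prop:model}. The isomorphism given there pulls back to that of Proposition \ref{prop:stable}, because the corolla components of $\phi$ are the $\kappa_B$. Hence \eqref{eq:compare} is an isomorphism on homology with coefficients in every tensor power of $U_J$.

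The homology of $X_J$ is tensorial, by Proposition \ref{prop:tensorial} and the spectral sequences of the universal cover and of the filtration of $\cI_J$. The homology of $Y_J\times\Omega\bK$ is tensorial by construction. Suppose that $\Phi_J$ has a nonzero relative homology group, and let $A$ be the lowest one. Then $A$ is tensorial. The relative Serre spectral sequence over $BG_J$ gives $(A\otimes U_J^{\otimes r})_{G_J}=0$ for all $r$. This contradicts Lemma \ref{lem:detect}. So $\Phi_J$ is a rational homology equivalence, and it induces an equivalence of Bousfield--Kan $\QQ$-completions.

Completion preserves a fibration with connected fibre if the fundamental group of the base acts nilpotently on the rational homology of the fibre \cite[II.5.1]{BK}. By Proposition \ref{prop:tensorial} this applies to $\widetilde X_J\to X_J\to B\cI_J$ and to the extensions which build up $\cI_J$. So the completion of $B\cI_J$ is aspherical, and the higher homotopy groups of the completion of $X_J$ are $\pi_jX_J\otimes\QQ$. The target of $\Phi_J$ is already complete. The theorem follows.
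\end{proof}

\subsection{Removing the handles}

We use the multiple disjunction theorem of Goodwillie and Klein \cite{GK}. Let $Q_1,\dots,Q_r$ be disjoint codimension zero submanifolds of a compact $d$-manifold $N$. Suppose that each $Q_i$ is built from $Q_i\cap\d N$ by handles of index at most $n\le d-3$. Then the cube $I\mapsto\Emb(\bigcup_{i\in I}Q_i,N)$, with embeddings fixed on $\d N$, is $(3-d+r(d-n-2))$-cartesian.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose disjoint infinite sets $J_1,\dots,J_r\subset\NN$. For $I\subseteq\{1,\dots,r\}$ put $J_I=\bigcup_{i\in I}J_i$. The maps $\Omega^2\Phi_{J_I}$ form a map of $r$-cubes. By Theorem \ref{thm:infinite} it is an isomorphism on rational homotopy groups at every vertex $I\ne\emptyset$. We claim that both cubes become arbitrarily highly cartesian as $r$ grows.

For the source it suffices to give an estimate for finite sets $S_i\subset J_i$ which does not depend on them. Let $N$ contain the blocks of all the $S_i$, and let $Q_i$ be the union of the blocks in $S_i$. By isotopy extension, $\Diff_\d(N_{S_I})$ is the fibre of
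\[
\Diff_\d(N)\longrightarrow\Emb\Bigl(\bigcup_{i\notin I}Q_i,N\Bigr).
\]
So the cube of diffeomorphism groups is $(2-d+r(n-2))$-cartesian. The cube of spaces of bundle maps is cartesian for $r\ge2$, since these are spaces of sections and the $Q_i$ are disjoint. As $n\ge3$, this proves the claim for the source.

In the target the factor $\Omega\bK$ is constant. The total cofibre of the cube of complexes $\fg_{J_I}$ is spanned by the graphs which have a leg labelled in each $U_{J_i}$. These have at least $r$ legs. By \eqref{eq:degree}, the total fibre therefore lies in degrees at least $(n-2)r-d+3$. This proves the claim for the target.

By the five lemma, the map between the homotopy limits over $I\ne\emptyset$ is an isomorphism on rational homotopy groups. Letting $r$ grow, we conclude the same for $\Omega^2\Phi_\emptyset$. Finally, $X_\emptyset\simeq\cS(M)$ and $\pi_jY_\emptyset=H_j(\cG(\pi))$.
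\end{proof}

\subsection{Diffeomorphisms, homeomorphisms and knots}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
The components of $\Map_\d(M,M)$ are contractible. So the components of the fibre of $\cS(M)\to B\Diff_\d(M)$ are those of the gauge group $\mathcal A$ of $TM$ relative to $\d M$. Rationally $BSO(d)$ is a product of Eilenberg--Mac\,Lane spaces, given by the Euler class and by $p_1,\dots,p_{n-1}$. Poincar\'e duality gives, for $j\ge1$,
\begin{equation}\label{eq:gauge}
\pi_j\mathcal A\otimes\QQ\cong H_{j+1}(\pi)\oplus\bigoplus_{i=1}^{n-1}H_{j+d+1-4i}(\pi).
\end{equation}

We show that the derivative $\pi_j\Diff_\d(M)\to\pi_j\mathcal A$ is rationally zero. An element of the source gives an $M$-bundle over $S^{j+1}$ which is fibre homotopy trivial relative to the boundary. Its image is measured by the differences between its vertical Euler and Pontryagin classes and those of the product. These lie in $H^*(M,\d M)\otimes H^{j+1}(S^{j+1})$. Glue on a trivial $M$-bundle to make the fibres closed; this is injective on the groups just named. The vertical Euler class is then a fibre homotopy invariant, so its difference is zero. Rational injectivity of assembly in $L$-theory makes the higher signatures of the total space homotopy invariant. So the difference of the Hirzebruch classes pairs trivially with $H^*(\pi)=H^*(M)$. It vanishes by duality, and hence so do the differences of the Pontryagin classes.

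For $j\ge2$, the group $\pi_jB\Diff_\d(M)\otimes\QQ$ is therefore the quotient of $\pi_j\cS(M)\otimes\QQ$ by a copy of the finite dimensional space \eqref{eq:gauge}.

Rationally, $KQ_{j+1}(\ZZ\pi)$ is the sum of $L_{j+d+1}(\ZZ\pi)$ and the invariants of duality in $K_{j+1}(\ZZ\pi)$ \cite{Nine}, \cite{HS}. Duality acts by $+1$ on $K_0(\ZZ)$ and by $-1$ on the higher rational $K$-groups of $\ZZ$ \cite{FH}. So our hypothesis gives
\[
KQ_{j+1}(\ZZ\pi)\otimes\QQ\cong H_{j+1}(\pi)\oplus\bigoplus_{i\ge1}H_{j+d+1-4i}(\pi).
\]
Insert this in Theorem \ref{thm:main} and cancel \eqref{eq:gauge}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torus}]
The map $\Map(\g,S^1)\to S^1\times H^1(\g;\ZZ)$ given by
\[
f\longmapsto\Bigl(\prod_vf(v)^{\mathrm{val}(v)-2},\,[f]\Bigr)
\]
commutes with splitting vertices. It has degree $2L-2\ne0$ on each component. Hence $H_j(\cG(\ZZ))=\mathsf B_j\oplus\mathsf B_{j-1}$, and Theorem \ref{thm:diff} gives (1).

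For the trivial group the theorem gives $\pi_jB\Diff_\d(D^d)\otimes\QQ\cong\mathsf B^0_j\oplus\mathsf P_j$, which is finite dimensional. This also holds for $j=1$, where both sides vanish.

Let $M=S^1\times D^{d-1}$. By smoothing theory, the fibre of $B\Diff_\d(M)\to B\Homeo_\d(M)$ is a union of components of $\Map_\d(M,\Top(d)/O(d))$. By Morlet's theorem its $j$-th homotopy group is the sum of $\pi_j$ and $\pi_{j-1}$ of $B\Diff_\d(D^d)$. The connecting map is induced by the topological derivative $\Homeo_\d(M)\to\Map_\d(M,\Top(d))$.

Lift to the universal cover $\RR\times D^{d-1}$. The derivative then factors through the homotopy fixed points of $\ZZ$ on the group of bounded homeomorphisms of the cover which fix its boundary. That group is contractible by the Alexander trick, scaling both factors. So the connecting map is zero, and (2) follows by cancellation.

Finally, isotopy extension gives a fibre sequence
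\[
\Emb_\d(D^{d-2},D^d)_{\mathrm{unknot}}\to B\Diff_\d(M)\to B\Diff_\d(D^d)
\]
(see \cite{FM}). It is split by including a disc in $M$. This gives (3).
\end{proof}

\subsection{The Pruning Lemma}\label{ss:prune}

\begin{proof}[Proof of Lemma \ref{lem:prune}]
We describe maps by their transposes, which act on labelled graphs. The differential then collapses an edge, or removes a leaf whose legs have equal labels. Every map and homotopy below is equivariant. Once two underlying graphs are fixed, its matrix has finitely many nonzero entries in each row and column. So it can be transposed and $F$ can be applied to it. Our filtrations depend only on the underlying graphs, and they give complete filtrations of the cochain complexes.

\emph{Step 1: reduction to one colour.} Enlarge the complex by asking only that each colour occur at least once. For each colour, the graphs in which it occurs at most twice form a subcomplex. The original complex is the total cofibre of the $k$-cube formed by the intersections of these subcomplexes.

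At the vertex of the cube where all colours are restricted, \eqref{eq:edges} gives $E\le3(L-1)+m+2k$. After the shift by $k$, this vertex contributes only in degrees at most $3(L+k-1)+m$.

At every other vertex some colour is unrestricted. Call its legs \emph{active} and all other legs \emph{inert}. Filtering by the number of inert legs, we may assume that only active leaves are removed. We may also number the inert legs, and take invariants afterwards. It remains to prove two statements about the complex of graphs with at least one active leg.
\begin{enumerate}
\item[(a)] If there is an inert leg, its homology vanishes for $E>0$.
\item[(b)] If there is no inert leg and $L\ge2$, its homology vanishes for $E>3L-3$.
\end{enumerate}
Let $I$ be the commutative algebra with a basis of orthogonal idempotents indexed by $\pi$. Removing a leaf multiplies the labels of its legs in $I$. In Steps 2 and 3 we exclude the case of $L=0$ with exactly one inert leg.

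\emph{Step 2: pruning.} The \emph{core} of a graph is obtained by deleting the active legs and then repeatedly deleting univalent vertices. The graph consists of its core with a forest attached at each core vertex. The forest must be nonempty if the vertex is bivalent in the core. We normalize the labels so that the edges of the forests are labelled $1$.

Filter by the number of core edges. What remains of the differential acts on the forests. The complex of nonempty forests at a vertex is homotopy equivalent to $I$. The equivalence multiplies the labels of a forest without edges and kills the other forests. The homotopy pulls a forest with at least two trees away from the core along a new edge, and is zero on a single tree. Here a leg counts as a tree.

So we may replace the complex by a quotient. It is spanned by cores in which some vertices, at least one, are \emph{marked} with an element of $\pi$, and all bivalent vertices are marked. Its differential collapses edges and multiplies the marks in $I$.

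\emph{Step 3: a contraction.} Filter by the number of unmarked vertices. Call an edge \emph{matching} if both of its ends are marked and its label carries one mark to the other. Only matching edges are now collapsed.

Let $\nu$ be the number of half-edges at marked vertices, including inert legs, which do not belong to matching edges. The differential preserves $\nu$. Let $h$ be the sum, over these half-edges, of the operation which inserts a bivalent vertex, marked so that the new edge is matching. Collapsing the new edge undoes the insertion, and all other collapses anticommute with it. So $h$ is a homotopy from multiplication by $\nu$ to zero, and the summands with $\nu>0$ are contractible.

If $\nu=0$, then by connectedness all vertices are marked, all edges are matching, and there is no inert leg. This proves (a). For (b), such a graph has just one labelling up to equivalence. So the summand $\nu=0$ is the ordinary complex of connected graphs with vertices of valence at least two. For $L\ge2$ the graphs with a bivalent vertex do not affect its homology \cite[Prop.~3.4]{Wi}. Now \eqref{eq:edges} gives (b).

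\emph{Step 4: rooted trees.} Suppose that $L=0$ and there is exactly one inert leg. Adjoin the trees without vertices, in degree $E=-1$. The result is the bar construction of $I$ for the commutative operad. Since that operad is Koszul, its natural map to the Harrison complex of $I$ is a homotopy equivalence on the graded pieces of the filtration by the number of legs. In characteristic zero the Harrison complex is a natural retract of the associative bar complex \cite{LV}. The latter is contracted by
\[
(g_1|g_2|\cdots|g_r)\longmapsto(g_1|g_1|g_2|\cdots|g_r).
\]
Deleting the adjoined trees creates homology only for $E=0$. This proves (a) in the remaining case.
\end{proof}

\end{document}
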